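\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\def\xR{\mathbf{R}}
\def\xN{\mathbf{N}}
\def\Ba{\mathbb{B}}
\def\eps{\varepsilon}
\def\mez{\frac12}
\def\ta{\mathfrak{a}}
\def\un{\mathbf{1}}
\numberwithin{equation}{section}

\title{Ill-posedness for gravity water waves at the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the gravity water waves equations in infinite depth are ill-posed in the scaling-critical Sobolev space, in arbitrary dimension. For generic initial data there is no time interval on which the free surface can remain a graph, even for weak solutions which are only required not to gain energy. When the free surface has dimension at least two, this gives the exact threshold, on the Sobolev and Besov scales, for the solvability of the Cauchy problem with generic small data.
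\end{abstract}

\section{Introduction}

This paper is about the lower end of the Cauchy theory for gravity water waves. Denote by $d$ the dimension of the free surface and by $s$ the Sobolev regularity of the trace of the velocity. Alazard, Burq and Zuily solved the Cauchy problem for $s>1+d/2$ in \cite{ABZ1}, and went below this index by means of Strichartz estimates in \cite{ABZ2}. Ifrim, Pineau and Tataru \cite{IPT} have recently reached, for small data and $d\ge3$, every $s$ larger than the scaling index
$$
s_c=\frac{d+1}{2}\cdot
$$
Two questions raised in \cite[\S1.2]{ABZ2} concern the other side of this threshold: to prove an ill-posedness result, and to decide whether data of finite energy have weak solutions.

We shall answer both questions for waves whose surface is a graph. In every dimension, and already for $s=s_c$, a generic datum has no such solution on any time interval, however rough the solution is allowed to be. For $d\ge 2$ this is optimal: as soon as $s>s_c$, a generic small datum has a unique global solution in the same class.

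The proof has two parts. The first one is elliptic: a perturbation of the surface which is small in the critical Sobolev space can change the Taylor coefficient at one point by an arbitrary factor. The second one is a blow-up argument, which shows that this coefficient plays the role of gravity at small scales for all weak solutions. When it is small, a small initial velocity produces a wave of size one.

\subsection{The equations and the initial data}

We set $n=d+1\geq 2$, $z=(x,y)\in\xR^d\times\xR$, $e=(0,1)$ and $\nabla=\nabla_{x,y}$. Open balls of $\xR^n$ are denoted by $\Ba(z,r)$. The depth is infinite and gravity is normalized to $1$. The fluid occupies $\Omega(t)=\{y<\eta(t,x)\}$, with boundary $\Sigma(t)$. Its velocity $v=\nabla\phi$ belongs to $L^2(\Omega(t))$, and
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\Delta\phi=0,\qquad \partial_t\phi+\tfrac12|\nabla\phi|^2+P+y=0&&\text{in }\Omega,\\
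&\partial_t\eta=\partial_y\phi-\nabla_x\eta\cdot\nabla_x\phi,\qquad P=0&&\text{on }\Sigma.
\end{aligned}
\right.
\end{equation}
As usual $\psi=\phi|_{\Sigma}$ and $(V,B)=v|_\Sigma$ are seen as functions of $x$.

A \emph{smooth datum} is a pair $U=(\eta,\psi)\in H^\infty(\xR^d)^2$. It determines $\phi$ by harmonic extension, hence $(V,B)$ and
$$
\rho_U=\un_{\{y<\eta\}},\qquad m_U=\rho_U\nabla\phi,\qquad E(U)=\mez\|m_U\|_{L^2(\xR^n)}^2+\mez\|\eta\|_{L^2(\xR^d)}^2 .
$$
For $s\ge0$ and $1\le q<\infty$, we denote by $X^s_q$ the closure of the set of all the corresponding $(\eta,\psi,V,B,m_U)$ in
$$
B^{s+\mez}_{2,q}\times B^{s+\mez}_{2,q}\times B^s_{2,q}\times B^s_{2,q}\times L^2(\xR^n).
$$
For $q=2$ the first four norms are the Sobolev norms used in \cite{ABZ1,ABZ2}. The last one gives a meaning to the velocity inside the fluid for all $s$. Then $X^s_q$ is a complete metric space, on which $\rho_U\in L^1_{loc}$, $m_U\in L^2$ and $E(U)$ depend continuously on $U$. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

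\subsection{Known regularity thresholds}

If $(\eta,\phi)$ solves \eqref{ww}, so does $\big(\lambda^{-1}\eta(\lambda^{1/2}t,\lambda x),\lambda^{-3/2}\phi(\lambda^{1/2}t,\lambda z)\big)$. This scaling preserves the homogeneous norm of $(\eta,V,B)$ in $H^{s_c+1/2}\times H^{s_c}\times H^{s_c}$. It also preserves the slope of the surface and the $C^{1/2}$ seminorm of the velocity.

For smooth data we shall use the following consequence of \cite[Theorem~1.2]{ABZ1}. The Taylor sign condition assumed there always holds in infinite depth, by the work of Wu \cite{Wu1,Wu2}.

\begin{theo}[from \cite{ABZ1,Wu1,Wu2}]\label{T:lwp}
For every smooth datum and every large $N$ there exist $T>0$ and a unique solution of \eqref{ww} with $(\eta,\psi)\in C^N([0,T];H^N\times H^N)$.
\end{theo}

We fix $N$ large in terms of $d$ and call these solutions \emph{classical}. They conserve the energy $E$. The gain obtained in \cite{ABZ2} over the index $1+d/2$ was improved by Ai \cite{Ai1,Ai2}. For $d=1$ and small critical control norms, Ai, Ifrim and Tataru \cite{AIT} reached $s=5/4$. For $d\ge2$ the best result is the following one, where $T_B$ is a paraproduct.

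\begin{theo}[from \cite{IPT}]\label{T:IPT}
Let $d\ge2$. There exists $\eps_*>0$ such that, if a smooth datum satisfies
\begin{equation}\label{small}
\|\eta\|_{\dot B^{s_c+1/2}_{2,1}}+\|\psi-T_B\eta\|_{\dot B^{s_c+1}_{2,1}}\le\eps_*,
\end{equation}
then its solution exists for all times and keeps its Sobolev regularity.
\end{theo}

Under \eqref{small}, Hadamard well-posedness is also proved in \cite{IPT}: for $s\ge s_c+1/12$ if $d=2$, for $s>s_c$ if $d=3$, and in the critical Besov space with $q=1$ if $d\ge4$.

In the negative direction, Ebin \cite{Ebin} proved ill-posedness when the Taylor coefficient is negative, which cannot happen here. The regularity of the flow map with surface tension is studied in \cite{CMSW}. For $d=1$, Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} constructed smooth waves which overturn. Rescaling a wave that breaks gives short lifespans below $s_c$. It gives no small data at $s=s_c$, and no statement of non-existence.

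\subsection{Weak formulation of the equations}

Let $\rho$ be the indicator function of the fluid, let $m=\rho v$, and extend $P$ by zero. Then \eqref{ww} implies
$$
\partial_t\rho+\dv m=0,\qquad \partial_tm+\dv(m\otimes m)+\nabla P=-\rho e\qquad\text{in }\xR^n .
$$
These equations make sense at the energy level. To obtain a class which is stable under weak limits, we also allow a Reynolds stress. Put $\rho_*=\un_{\{y<0\}}$.

\begin{defi}\label{D:sol}
A \emph{relaxed solution} on $[0,T)$ with datum $U$ is a triple $(\rho,m,S)$ as follows. The functions $\rho,m$ are measurable on $(0,T)\times\xR^n$, $S(t)$ is a weakly measurable family of measures on $\xR^n$ with values in symmetric matrices, and:
\begin{enumerate}[i)]
\item $0\le\rho\le1$, $m=0$ where $\rho=0$, and $S\ge m\otimes m/\rho$;
\item for all $f,\varphi\in C^\infty_0([0,T)\times\xR^n)$ with $\dv\varphi=0$,
\begin{align*}
&\iint\big(\rho\,\partial_tf+m\cdot\nabla f\big)+\int\rho_Uf(0)=0,\\
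&\iint\big(m\cdot\partial_t\varphi+S:\nabla\varphi-\rho\, e\cdot\varphi\big)+\int m_U\cdot\varphi(0)=0;
\end{align*}
\item for almost every $t$, $\displaystyle\ \mez\int\tr S(t)+\int|y|\,|\rho(t)-\rho_*|\le E(U)$.
\end{enumerate}
It is a \emph{weak solution} if moreover $\rho\in\{0,1\}$ and $S=m\otimes m$.
\end{defi}

We always choose the representative of $\rho$ which is weakly continuous in time. Weak solutions may carry vorticity, and their domain is arbitrary. If this domain lies under a graph, then $\partial_y\rho\le0$. Classical solutions are weak solutions. By Lemma~\ref{L:comp} below, all their weak limits are relaxed solutions satisfying $\partial_y\rho\le0$. This covers the rough solutions which are constructed by approximation.

To describe the surface without choosing coordinates, we shall use the flatness
$$
\fl(\rho;z,r)=\min_H\frac1{|\Ba(z,r)|}\int_{\Ba(z,r)}|\rho-\un_H|,
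$$
where $H$ ranges over all half-spaces.

\subsection{Ill-posedness and the exact threshold}

We say that $(s,q)$ is \emph{rough} if $s<s_c$, or if $s=s_c$ and $q>1$. This includes the critical Sobolev space $X^{s_c}_2$. Our main result is the following.

\begin{theo}\label{T1}
Let $d\ge1$. There exist $\delta_d>0$ and $M_d>0$ with the following properties. Let $(s,q)$ be rough. For generic $U\in X^s_q$, for every $T>0$, every relaxed solution on $[0,T)$ with datum $U$ and every ball $D\subset\xR^d$:
\begin{enumerate}[i)]
\item the inequality $\partial_y\rho\le0$ fails in $(0,T)\times D\times\xR$; in particular there is no weak solution whose free surface is the graph of a measurable function;
\item there exist $t<T$, $r<T$ and $z\in D\times\xR$ such that $\fl(\rho(t);z,r)>\delta_d$.
\end{enumerate}
If $s=s_c$ and $\|\nabla_x\eta\|_{L^\infty}$ is added to the norm defining $X^s_q$, then for generic $U$ statement ii) still holds, and i) holds for every ball such that $\sup_D|\nabla_x\eta|>M_d$.
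\end{theo}

\begin{rema}
For $s=s_c$ the initial surface is asymptotically flat: $\fl(\rho_U;z,r)\to0$ as $r\to0$, uniformly in $z$ (see \eqref{omega}). So ii) shows that the loss of regularity is geometric, and cannot be repaired by another parametrization. The last assertion shows that it also occurs for $C^1$ surfaces.
\end{rema}

\begin{coro}\label{C1}
Let $(s,q)$ be rough and $T>0$. The smooth data which have no classical solution on $[0,T]$ are dense in $X^s_q$. In particular they can be arbitrarily small in the critical Sobolev space.
\end{coro}

The next result shows that ill-posedness persists under the Taylor sign condition, for a fluid which is initially at rest and has an arbitrarily small slope.

\begin{theo}\label{T2}
Let $d\ge1$, $1<q<\infty$ and $\eps>0$. There exists a radial, compactly supported function $\eta_0\in C^1(\xR^d)\cap C^\infty(\xR^d\setminus\{0\})$, with
$$
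\|\eta_0\|_{B^{s_c+1/2}_{2,q}}+\|\nabla_x\eta_0\|_{L^\infty}\le\eps,
$$
such that the datum $(\eta_0,0)$ has the following properties.
\begin{enumerate}[i)]
\item The initial pressure satisfies $P_0(z)\ge2^{-n}\dist(z,\Sigma_0)$ in the fluid.
\item There is no $T>0$ and no weak solution on $[0,T)$ whose velocity is bounded in $C^{1/2}(\Omega(t))$, uniformly in time. In particular there is none such that
$$
\eta\in L^\infty\big(0,T;B^{s_c+1/2}_{2,q}\big),\qquad(V,B)\in L^\infty\big(0,T;B^{s_c}_{2,q}\big),
$$
the velocity being the bounded harmonic extension of $(V,B)$.
\end{enumerate}
\end{theo}

Finally, combining our estimates with Theorem~\ref{T:IPT}, we show that the range in Theorem~\ref{T1} cannot be enlarged when $d\geq 2$.

\begin{theo}\label{T3}
Let $d\ge2$ and assume that $(s,q)$ is not rough. There is a ball centered at $0$ in $X^s_q$ in which a generic datum $U$ has exactly one relaxed solution on each interval $[0,T)$. It is a weak solution, its free surface is a graph, and its energy equals $E(U)$ for almost every $t$. It is the limit in $L^2_{loc}$ of the classical solutions associated with any sequence of smooth data converging to $U$.
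\end{theo}

\begin{rema}
Thus for $d\ge2$, and in particular for three-dimensional waves, a generic small datum in $X^s_q$ has a weak solution bounded by a graph if and only if $s>s_c$, or $s=s_c$ and $q=1$. The well-posedness results of \cite{IPT} are optimal on the Sobolev scale for $d\ge3$ and on the Besov scale for $d\ge4$. We do not decide whether Hadamard well-posedness holds for all data when $d=2$ and $s_c<s<s_c+1/12$, or when $d=1$ and $s_c<s<5/4$. Nor do we treat domains with a bottom.
\end{rema}

\subsection{The role of the Taylor coefficient}

Let $\ta=|\nabla P|$ at some point of the free surface. Near this point, a disturbance of length $r\ll1$ should evolve as a water wave with gravity $\ta$. A wave whose slope is of size one then has velocity $\sqrt{\ta r}$, and the critical norm of this velocity is $\sqrt\ta$. Now give the surface a conical crest of slope $\eps$ over $N$ dyadic scales. This costs $\eps N^{1/q}$ in $X^{s_c}_q$ and divides $\ta$ by roughly $2^{c\eps N}$. A trough multiplies $\ta$ by a similar factor. When $q>1$, the cost can tend to zero while the factor tends to infinity.

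Several ingredients are known in other settings. The degeneracy of the Taylor coefficient at a crest is central in the work of Kinsey and Wu \cite{KW}. The failure of the Hopf lemma in $C^1$ domains is classical, see \cite{Saf}. Accumulating small effects over many scales in a critical Sobolev space is the idea of Bourgain and Li \cite{BL} for the Euler equation. The relative energy of Section~\ref{S:rel} follows Brenier, De Lellis and Sz\'ekelyhidi \cite{BDS}; related weighted distances between two domains appear in \cite{FH,IPTT}. For the use of the Baire theorem, see \cite{ST} on ill-posedness and \cite[Chapter~4]{Lions} on uniqueness.

\section{Compactness}

Given a vector or a continuous vector field $\xi$, we set
$$
S^\xi=S-m\otimes\xi-\xi\otimes m+\rho\,\xi\otimes\xi .
$$
With $w=m-\rho\xi$ one has $S^\xi-w\otimes w/\rho=S-m\otimes m/\rho$. Therefore condition i) in Definition~\ref{D:sol} implies
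\begin{equation}\label{CS}
S^\xi\ge0,\qquad |w|^2\le|w|^2/\rho\le\tr S^\xi .
\end{equation}
Conversely, i) follows from $0\le\rho\le1$ and from $S^\xi\ge0$ for all constant $\xi$. Moreover $|y||\rho-\rho_*|=y(\rho-\rho_*)$. So all the conditions in the definition of a relaxed solution are affine equations or inequalities.

\begin{lemm}\label{L:comp}
Let $T<\infty$ and let $U$ be a datum. Suppose that $(\rho_k,m_k,S_k)$ satisfy conditions i) and ii) of Definition~\ref{D:sol}, with initial values converging to $(\rho_U,m_U)$ in the sense of distributions, and with $e$ replaced by continuous functions $e_k(t)$ converging uniformly to $e$. Suppose also that, for every ball $\Ba$,
\begin{equation}\label{locen}
\limsup_{k\to\infty}\ \esssup_{0<t<T}\Big(\mez\int_\Ba\tr S_k+\int_\Ba|y||\rho_k-\rho_*|\Big)\le E(U).
\end{equation}
Then a subsequence converges, in the sense of distributions, to a relaxed solution with datum $U$. Moreover $\int\rho_k(t)f\to\int\rho(t)f$ uniformly in $t$, for every $f\in L^1(\xR^n)$.
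\end{lemm}

\begin{proof}
By \eqref{CS} and \eqref{locen}, $S_k(t)$ is locally bounded as a measure and $m_k(t)$ is locally bounded in $L^2$, uniformly in $t$. Hence $\partial_t\rho_k$ is bounded in $L^\infty(0,T;H^{-1}_{loc})$. Weak-$*$ compactness and the Ascoli theorem give a subsequence which converges as stated. Conditions i) and ii) pass to the limit since they are affine. The limit satisfies iii) with integrals restricted to any ball, and we let the ball increase to $\xR^n$.
\end{proof}

The lemma applies in particular to relaxed solutions whose data converge to $U$ in $X^s_q$.

\begin{lemm}\label{L:closed}
Each of the following properties is preserved under the convergence in Lemma~\ref{L:comp}:
\begin{enumerate}[i)]
\item $b\cdot\nabla\rho\le0$ in a given open set, where $b\in\xR^n$ is fixed;
\item $\fl(\rho(t);z,r)\le\delta$, where $t,z,r,\delta$ are fixed;
\item for almost every $(t,z_1,z_2)$,
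\begin{equation}\label{HK}
|\rho(t,z_2)m(t,z_1)-\rho(t,z_1)m(t,z_2)|\le K|z_1-z_2|^{1/2}.\tag{$H_K$}
\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
The first point is clear. For the second one, extract a subsequence such that the indicator functions of the optimal half-spaces converge in $L^1(\Ba(z,r))$, and use $|\rho-\un_H|=\rho+\un_H-2\rho\un_H$. For the third one, test against $\theta(t)f_1(z_1)f_2(z_2)$. The convergence of $\rho_k$ being uniform in time, $\rho_k(t,z_2)m_k(t,z_1)$ converges weakly in $L^2_{loc}$ to $\rho(t,z_2)m(t,z_1)$. Pointwise bounds are preserved by weak limits.
\end{proof}

For a weak solution, \eqref{HK} says that the $C^{1/2}$ seminorm of the velocity in the fluid is at most $K$.

\section{The relative energy}\label{S:rel}

In this section we fix a classical solution on $[0,T]$. We denote by $\chi$ the indicator function of its domain, and set $\pi=P+y$ and $D_t=\partial_t+v\cdot\nabla$. Constants depend on this solution.

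\subsection{Extension of a classical solution}

Fix an integer $k>n/2+2$. By elliptic regularity (see \cite[Chapter 2]{Lannes}), in the variables $(x,y-\eta)$ the functions $v$ and $\nabla\pi$ belong to $C^2([0,T];H^{k+2})$ on the lower half-space. Moreover $\pi=-\partial_t\phi-\mez|v|^2$ and $\partial_t\pi$ are bounded. Since $\Omega$ lies in a half-space, the maximum principle holds in $\Omega$ for bounded functions. At each time, $P$ is therefore the only solution of
\begin{equation}\label{pres}
-\Delta P=|\nabla v|^2\ \text{ in }\Omega,\qquad P=0\ \text{ on }\Sigma,\qquad P+y\in L^\infty(\Omega).
\end{equation}
The maximum principle and the Hopf lemma give, as in \cite{Wu2},
\begin{equation}\label{Hopf}
C^{-1}(\eta-y)\le P\le C(\eta-y)\quad\text{in }\Omega.
\end{equation}

Denote by $Y$ the space of bounded continuous functions $f$ on $\xR^n$ such that $\nabla f\in L^2(\xR^n)$ and $f(\cdot,0)\in L^2(\xR^d)$. It contains $H^k(\xR^n)$.

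\begin{lemm}\label{L:ext}
One can extend $v$ and $P$ to $[0,T]\times\xR^n$ in such a way that:
\begin{enumerate}[i)]
\item $\dv v=0$ and $v\in C^1([0,T];H^k(\xR^n))$;
\item $P$ is of class $C^1$, the functions $\nabla P,\partial_tP$ are bounded and Lipschitz in $z$, and $\pi,\partial_t\pi$ are bounded in $Y$;
\item $P<0$ above $\Sigma$, the field $F=D_tv+\nabla\pi$ vanishes in $\Omega$, and $|F|^2+|D_tP|\le C|P|$ everywhere.
\end{enumerate}
If $v(0)$ vanishes in $\Omega(0)$, so does its extension.
\end{lemm}

\begin{proof}
Write $v=(v_x,v_y)$. The field $\hat v(x,y)=(v_x,v_y-\nabla_x\eta\cdot v_x)(x,y+\eta)$ is divergence free in $\{y<0\}$. Following \cite{KMPT}, for $y>0$ we set
$$
\hat v(x,y)=\sum_{j=1}^{k+4}c_j\,(-j\hat v_x,\hat v_y)(x,-jy),\qquad\text{where}\quad\sum_jc_j(-j)^l=1\quad(0\le l\le k+3).
$$
This extension is divergence free and belongs to $H^{k+2}$. Undoing the change of variables gives i).

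Let $a=-\partial_yP|_\Sigma$. By \eqref{Hopf} it is bounded below by a positive constant, and $a-1=-\partial_y\pi|_\Sigma$ belongs to $C^2([0,T];H^{k+1})$. Put $L=1+2\sup|\eta|$. Choose a smooth function $0\le\theta(y)\le1$, equal to $1$ for $y\le L$ and to $0$ for $y\ge L+1$. For $y>\eta$ we set
$$
P=\theta\,a\,(\eta-y)-(1-\theta)y,\qquad\text{that is}\qquad\pi=\theta\,\big(a\eta-(a-1)y\big).
$$
The values of $P$ and $\partial_yP$ on both sides of $\Sigma$ agree, and ii) follows. Also $P$ has the sign of $\eta-y$ and $|P|\ge c|\eta-y|$. The field $F$ is bounded, Lipschitz in $z$, and vanishes in $\Omega$ by the Euler equation. The function $D_tP$ is Lipschitz in $z$ and vanishes on $\Sigma$ by the kinematic condition. This proves iii).
\end{proof}

\subsection{The stability estimate}

For a relaxed solution $(\rho,m,S)$ with an arbitrary datum $U$, define
\begin{align*}
\mathcal E(t)&=\mez\int\tr S^{v}+\int|P|\,|\rho-\chi|,\\
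\mathcal E_0(U)&=\mez\int|m_U-\rho_Uv(0)|^2+\int|P(0)|\,|\rho_U-\chi(0)| .
\end{align*}

\begin{prop}\label{P:rel}
There exists $C$, depending only on the classical solution, such that $\mathcal E(t)\le e^{Ct}\mathcal E_0(U)$ for almost every $t$ at which both solutions are defined. In particular, a relaxed solution which has the same datum as the classical solution is equal to $(\chi,\chi v,\chi v\otimes v)$.
\end{prop}

\begin{proof}
Set $\sigma=\rho-\chi$, $\mu=m-\chi v$, $\Theta=S-\chi v\otimes v$. Subtracting the weak formulations of the two solutions, we get $\partial_t\sigma+\dv\mu=0$ and, against divergence free fields, $\partial_t\mu+\dv\Theta=-\sigma e$.

\emph{Step 1: admissible test functions.} The quantities $\|\mu(t)\|_{L^2}$ and $\int|y||\sigma(t)|$, and the total mass of $\Theta(t)$, are bounded. Since $|\sigma|\le1$, we have $\big(\int|\sigma|dy\big)^2\le4\int|y||\sigma|dy$ for each $x$. We use this in the region $|y|\le1$, together with $\|\sup_{|y|\le1}|f|\|_{L^2_x}\le C\|f\|_Y$. In the region $|y|>1$ we use that $f$ is bounded. This gives
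$$
\int|\sigma f|\le C'\|f\|_Y .
$$
Compactly supported divergence free fields are dense among the divergence free fields of $H^k(\xR^n)$. Hence $v$ can be used as a test field in the equation for $\mu$.

Likewise $f=\mez|v|^2-\pi$ can be used in the equation for $\sigma$. Indeed, multiply $f$ by a cut-off $\theta_L(z)=\theta_1(z/L)$, where $\theta_1=1$ on the unit ball. Since $\|f(\cdot,y)\|_{L^2}\le(1+|y|^{1/2})\|f\|_Y$, the function $f\nabla\theta_L$ is bounded in $L^2$. It is supported in $|z|\ge L$, so its pairing with $\mu$ tends to zero.

\emph{Step 2: the computation.} We have
\begin{equation}\label{Sv}
S^v=\Theta-\mu\otimes v-v\otimes\mu+\sigma\,v\otimes v,\qquad|P||\sigma|=-P\sigma=(y-\pi)\sigma.
\end{equation}
Denote by $E(t)$ the left-hand side of iii) in Definition~\ref{D:sol}, and by $\bar E$ the constant energy of the classical solution. Then
$$
\mathcal E(t)=E(t)-\bar E-\int\mu\cdot v+\int\sigma f .
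$$
The same identity holds at $t=0$, with $\mathcal E_0(U)$ and $E(U)$. By Step 1, the time derivative of the last two terms is
$$
\int\Big(-\mu\cdot\partial_tv-\Theta:\nabla v+\sigma v_y+\sigma\,(v\cdot\partial_tv-\partial_t\pi)+\mu\cdot\nabla\big(\tfrac12|v|^2-\pi\big)\Big).
$$
By \eqref{Sv},
$$
\Theta:\nabla v=S^v:\nabla v+\mu\cdot(v\cdot\nabla v)+\mu\cdot\nabla\tfrac12|v|^2-\sigma\,v\cdot(v\cdot\nabla v).
$$
We also have $v\cdot D_tv=v\cdot F-v\cdot\nabla\pi$ and $D_tP=D_t\pi-v_y$. With $w=\mu-\sigma v=m-\rho v$, and since $E(t)\le E(U)$, we obtain for almost every $t$
$$
\mathcal E(t)\le\mathcal E_0(U)-\int_0^t\!\!\int\big(S^v:\nabla v+w\cdot F+\sigma D_tP\big).
$$

\emph{Step 3: conclusion.} The first term in the integral is bounded by $C\tr S^v$ and the third one by $C|P||\sigma|$. On the support of $F$ we have $\rho=\sigma$. So \eqref{CS} and Lemma~\ref{L:ext} give
$$
2|w\cdot F|\le|w|^2/\rho+\rho|F|^2\le\tr S^v+C|P||\sigma| .
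$$
The estimate follows from the Gronwall lemma. If $\mathcal E=0$, then $\rho=\chi$, $S^v=0$ and $w=0$, which is the last assertion.
\end{proof}

\section{Blowing up a point of the free surface}

\subsection{The limit problem}

Let $\bar U$ be a smooth datum. We keep the notations of Section~\ref{S:rel} for its classical solution. Let $z_0\in\Sigma(0)$, let $\nu$ be the outward unit normal at $z_0$, and let $Q$ be a rotation such that $Qe=\nu$. We write
$$
\nabla P(0,z_0)=-\ta\,\nu,\qquad\ta>0,
$$
and call $\ta$ the Taylor coefficient of $\bar U$ at $z_0$. Let $Z(t)$ solve $\dot Z=v(t,Z)$, $Z(0)=z_0$. It stays on $\Sigma(t)$, and $\ddot Z+e=-\nabla P(t,Z)$.

For $r>0$ put $\tau=\sqrt{r/\ta}$. We make the change of variables $t=\tau t'$, $z=Z(t)+rQz'$, and set
\begin{equation}\label{zoom}
\rho'=\rho,\qquad m'=\frac\tau r\,Q^{-1}(m-\rho\dot Z),\qquad S'=\frac{\tau^2}{r^2}\,Q^{-1}S^{\dot Z}Q .
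\end{equation}
Here $S$ is transformed as a density, so that $\int\tr S'\,dz'=(\ta r^{n+1})^{-1}\int\tr S^{\dot Z}dz$ over corresponding sets.

\begin{prop}\label{P:zoom}
Let $U^\flat$ be a smooth datum with a classical solution on $[0,T']$. Let $U_r$ be data such that, as $r\to0$,
\begin{enumerate}[a)]
\item the transforms of $(\rho_{U_r},m_{U_r})$ by \eqref{zoom} converge to $(\rho_{U^\flat},m_{U^\flat})$ in the sense of distributions;
\item $(\ta r^{n+1})^{-1}\mathcal E_0(U_r)\to E(U^\flat)$.
\end{enumerate}
For each $r$, take any relaxed solution with datum $U_r$, defined at least on $[0,\tau T')$. Then its transform converges on $[0,T')$, in the sense of Lemma~\ref{L:comp}, to the classical solution with datum $U^\flat$.
\end{prop}

\begin{proof}
In the frame which moves with $Z$, the triple $(\rho,m-\rho\dot Z,S^{\dot Z})$ satisfies conditions i) and ii) of Definition~\ref{D:sol}, with $e$ replaced by $e+\ddot Z$. To see this, test the momentum equation with $\varphi(t,z-Z)$ and the continuity equation with $\dot Z\cdot\varphi(t,z-Z)$. Therefore $(\rho',m',S')$ satisfies i) and ii) with $e$ replaced by
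$$
e_r(t')=-\ta^{-1}Q^{-1}\nabla P(\tau t',Z(\tau t')),
$$
which converges uniformly to $e$.

Let us check \eqref{locen} on a ball $\Ba$ in the variable $z'$. Uniformly on $[0,T']\times\Ba$,
$$
\frac\tau r\,(v-\dot Z)=O(\tau),\qquad P':=\frac{P}{\ta r}\longrightarrow-y' .
$$
With $w=m-\rho v$ we have $\tr S^{\dot Z}=\tr S^v+2w\cdot(v-\dot Z)+\rho|v-\dot Z|^2$, and $|w|^2\le\tr S^v$. Moreover
$$
|P'||\rho'-\chi|=(P')_+-\rho'P',\qquad|y'||\rho'-\rho_*|=(-y')_++\rho'y',
$$
and these two quantities differ by at most $2|P'+y'|$. By Proposition~\ref{P:rel} and b), it follows that
$$
\mez\int_\Ba\tr S'+\int_\Ba|y'||\rho'-\rho_*|\le\frac{e^{C\tau T'}\mathcal E_0(U_r)}{\ta r^{n+1}}+o(1)=E(U^\flat)+o(1),
$$
uniformly for almost every $t'<T'$. By Lemma~\ref{L:comp}, any sequence $r\to0$ has a subsequence along which the transforms converge to a relaxed solution with datum $U^\flat$. By Proposition~\ref{P:rel} again, now applied to $U^\flat$, the limit is the classical solution.
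\end{proof}

\subsection{Two families of perturbations}

Let $\Gamma$ be the fundamental solution of the Laplacian in $\xR^n$ and put
$$
\Phi(z)=(\partial_y^n\Gamma)(z-e).
$$
This function is harmonic outside $e$, radial in $x$, and homogeneous of degree $-2d$ in $z-e$.

\begin{lemm}\label{L:seed}
Write $\bar U=(\eta,\psi)$ and $z_0=(x_0,\eta(x_0))$. Conditions a) and b) of Proposition~\ref{P:zoom} hold in the two following cases.
\begin{enumerate}[i)]
\item The function $\eta$ is affine near $x_0$, with gradient $\zeta$. The datum $U_r$ has the same surface as $\bar U$ and has the potential
$$
\phi_r(z)=\phi(z)+\sqrt\ta\,r^{3/2}\,\Phi\big(Q^{-1}(z-z_0)/r\big),
$$
and $U^\flat=(0,\Phi|_{y=0})$. In this case $U_r$ is a smooth datum for small $r$, and
\begin{equation}\label{cost}
\limsup_{r\to0}\|U_r-\bar U\|_{X^{s_c}_1}\le C_\zeta\sqrt\ta,
\end{equation}
where $C_\zeta$ depends only on $\zeta$ and $d$.
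\item We have $\psi=0$, $z_0=0$, $Q=I$, and $\eta=0$ near $0$. For some $h\in C^\infty_0(\xR^d)$,
$$
U_r=(\eta+rh(\cdot/r),0),\qquad U^\flat=(h,0).
$$
\end{enumerate}
\end{lemm}

\begin{proof}
$i)$ For small $r$ the ball $\Ba(z_0+r\nu,r)$ does not meet $\Omega$. So $\phi_r$ is harmonic in $\Omega$, and is the harmonic extension of its trace, which belongs to $H^\infty$. On any bounded set, the transformed domain $\Omega'$ is $\{y'<0\}$ for small $r$, and the transformed velocity is $\nabla\Phi+O(\tau)$. This gives a). Moreover
$$
(\ta r^{n+1})^{-1}\mathcal E_0(U_r)=\mez\int_{\Omega'}|\nabla\Phi|^2\longrightarrow\mez\int_{y<0}|\nabla\Phi|^2
$$
by dominated convergence, which is b).

To prove \eqref{cost}, first replace $\eta$ by its affine part at $x_0$. The perturbations of $(V,B)$ and of $\psi$ then take the form
$$
\sqrt\ta\,r^{1/2}G_1\Big(\frac{x-x_0}r\Big),\qquad\sqrt\ta\,r^{3/2}G_0\Big(\frac{x-x_0}r\Big),
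$$
where $G_0,G_1\in H^\infty$ depend only on $\zeta$. By scaling, the first one is bounded by $C_\zeta\sqrt\ta$ in $B^{s_c}_{2,1}$, and the second one is $O(r^{1/2})$ in $B^{s_c+1/2}_{2,1}$. The errors made in this replacement are supported at a fixed distance from $x_0$. By the homogeneity of $\Phi$, they tend to zero in every Sobolev space. Finally $\|m_{U_r}-m_{\bar U}\|_{L^2}^2=2\mathcal E_0(U_r)\to0$.

$ii)$ All the initial velocities vanish, and a) is clear. The rescaled relative energy is $\int|P'(0)|\,|\un_{\{y<h\}}-\rho_*|$. It tends to $\mez\int h^2$ since $P'\to-y'$ locally uniformly.
\end{proof}

\section{The Taylor coefficient at a crest}

Fix a radial function $\kappa\in C^\infty_0(\xR^d)$, non-increasing in $|x|$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$. Set
$$
\beta(x)=|x|\big(\kappa(x)-\kappa(2x)\big)\ge0,\qquad\eps_N=N^{-1}(\log N)^2 .
$$
For $r_0=2^{-J}$ and $r_1=2^{-J-N}$, the truncated cone
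\begin{equation}\label{cone}
h_{J,N}(x)=\eps_N\sum_{j=J}^{J+N-1}2^{-j}\beta(2^jx)=\eps_N|x|\big(\kappa(x/r_0)-\kappa(x/r_1)\big)
\end{equation}
is nonnegative, vanishes for $|x|\le r_1/2$, and satisfies
\begin{equation}\label{cone2}
h_{J,N}(x)\ge\eps_N(|x|-r_1)\quad\text{for }|x|\le r_0/2 .
\end{equation}

\begin{lemm}\label{L:Besov}
For $g\in C^\infty_0(\xR^d)$ and $1\le q<\infty$,
$$
\Big\|\sum_{j\ge0}c_j2^{-j}g(2^j\cdot)\Big\|_{B^{s_c+1/2}_{2,q}}\le C_g\|c\|_{\ell^q}.
$$
In particular, if $q>1$, then $h_{J,N}\to0$ in $B^{s_c+1/2}_{2,q}\cap W^{1,\infty}$ as $N\to\infty$.
\end{lemm}

\begin{proof}
Let $\Delta_l$ be the Littlewood--Paley blocks, and recall that $s_c+\mez=1+d/2$. We use the $L^2$ norm of $g$ when $l\le j$, and a higher Sobolev norm when $l>j$. This gives
$$
2^{l(1+d/2)}\big\|\Delta_l\big(2^{-j}g(2^j\cdot)\big)\big\|_{L^2}\le C_g2^{-|l-j|},
$$
and we conclude by Young's inequality. For $h_{J,N}$ the norm is $O(\eps_NN^{1/q})$ and the slope is $O(\eps_N)$.
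\end{proof}

We shall use barriers built on the following identities. If $\varrho=|z-z_*|$ and $\xi=-\nu\cdot(z-z_*)$ with $|\nu|=1$, then for every real $\gamma$,
\begin{equation}\label{lap}
\Delta(\varrho^\gamma\xi)=\gamma(\gamma+n)\varrho^{\gamma-2}\xi,\qquad\Delta\varrho^{1+\gamma}=(1+\gamma)(\gamma+n-1)\varrho^{\gamma-1}.
\end{equation}

\begin{prop}\label{P:crest}
Let $q>1$ and $\delta>0$, let $U$ be a smooth datum, and let $x_0,\zeta\in\xR^d$. There exists a smooth datum $\bar U$ such that
\begin{enumerate}[i)]
\item $\|\bar U-U\|_{X^{s_c}_q}\le\delta$;
\item $\bar\eta$ is affine near $x_0$, with gradient $\zeta$;
\item the Taylor coefficient of $\bar U$ at $(x_0,\bar\eta(x_0))$ is at most $\delta$.
\end{enumerate}
If $\zeta=\nabla_x\eta(x_0)$, one can require in addition that $\|\nabla_x(\bar\eta-\eta)\|_{L^\infty}\le\delta$.
\end{prop}

\begin{proof}
We may assume that $x_0=0$.

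\emph{Step 1: removing fluid.} Let $h\le0$ be smooth and supported in the unit ball. Let $U_h$ be the datum with surface $\eta+h$ whose potential is the restriction of $\phi$. Extend $\phi$ smoothly across $\Sigma$. The changes in $\psi,V,B$ are then of the form $h(x)G(x,h(x))$ with $G$ smooth. The space $B^{s_c+1/2}_{2,q}$ is an algebra, stable under smooth composition (see \cite[Chapter~2]{BCD}). Also $\|m_{U_h}-m_U\|_{L^2}\le C\|h\|_{L^1}^{1/2}$. Hence $U_h\to U$ in $X^{s_c}_q$ when $h\to0$ in $B^{s_c+1/2}_{2,q}$.

\emph{Step 2: prescribing the tangent plane.} Take $h=-\alpha\kappa+h_1+h_2$, where $\alpha>0$ and
\begin{align*}
h_1(x)&=-\kappa(x/\lambda)\big(\eta(x)-\eta(0)-x\cdot\nabla_x\eta(0)\big),\\
h_2(x)&=\frac1N\sum_{j=N}^{2N-1}\kappa(2^jx)\,x\cdot(\zeta-\nabla_x\eta(0)).
\end{align*}
The norm of $h_1$ in $B^{s_c+1/2}_{2,q}\cap W^{1,\infty}$ is $O(\lambda)$. By Lemma~\ref{L:Besov}, the norm of $h_2$ in $B^{s_c+1/2}_{2,q}$ is $O(N^{1/q-1})$. Fix $\alpha$ small, then take $\lambda$ small and $N$ large. Then $h\le0$, $h$ is small, and $\eta+h$ is affine near $0$ with gradient $\zeta$. If $\zeta=\nabla_x\eta(0)$, then $h_2=0$ and $h$ is also small in $W^{1,\infty}$.

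We may therefore assume from now on that $\eta(x)=\eta(0)+\zeta\cdot x$ for $|x|\le r_0=2^{-J}\le1$. Let $z_0=(0,\eta(0))$ and let $\nu$ be the outward normal at $z_0$.

\emph{Step 3: the crest.} We take $\bar U=U_h$ with $h=-h_{J,N}$, and let $N\to\infty$. By Step 1 and Lemma~\ref{L:Besov}, it only remains to show that the Taylor coefficient $\ta_N$ at $z_0$ tends to zero.

Denote by $\bar\Omega\subset\Omega$ the new domain and by $\bar P$ the new initial pressure. The velocity is unchanged. So \eqref{pres} and the maximum principle give $0\le\bar P\le P$ in $\bar\Omega$. Thus there exists $C_0$, independent of $N$, such that
$$
0\le\bar P\le C_0,\qquad0\le-\Delta\bar P\le C_0\qquad\text{in }\bar\Omega\cap\Ba(z_0,1).
$$
Put $z_*=z_0+r_1\nu$, define $\varrho,\xi$ as in \eqref{lap}, and let $\mathcal O=\bar\Omega\cap\{\varrho<r_0/4\}$. With $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$, we have
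$$
\langle\zeta\rangle(\xi-r_1)=\eta(0)+\zeta\cdot x-y .
$$
In $\mathcal O$ this quantity is nonnegative, and it is at least $\eps_N(|x|-r_1)$ by \eqref{cone2}. It follows that $|x|\le\langle\zeta\rangle\xi/\eps_N$ and $\varrho\le2\langle\zeta\rangle(|x|+\xi)$. Therefore
$$
\xi\ge2\vartheta\varrho\quad\text{in }\mathcal O,\qquad\text{where }\vartheta=\frac{\eps_N}{8\langle\zeta\rangle^2}\cdot
$$
Let $\gamma=\vartheta/(2n+2)$ and $b=\varrho^\gamma(\xi-\vartheta\varrho)$. In $\mathcal O$ we have $\vartheta\varrho^{1+\gamma}\le b\le\varrho^{1+\gamma}$ and, by \eqref{lap},
$$
\Delta b\le\big(\gamma(n+1)-\vartheta\big)\varrho^{\gamma-1}\le-\vartheta/2 .
$$
With $K=16C_0/(\vartheta r_0^2)$, the function $Kb-\bar P$ is superharmonic in $\mathcal O$ and nonnegative on $\partial\mathcal O$. Hence $\bar P\le Kb$ in $\mathcal O$.

The set $\bar\Omega\cap\Ba(z_0,r_1/2)$ is a half-ball, in which $\bar P\le4Kr_1^{1+\gamma}$. Since $\bar P$ vanishes on its flat side, the boundary gradient estimate gives
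$$
\ta_N\le C\big(Kr_1^\gamma+C_0r_1\big)\le C'\eps_N^{-1}2^{-c\,\eps_NN},
$$
where $c,C'>0$ do not depend on $N$. As $\eps_NN=(\log N)^2$, this tends to zero.
\end{proof}

\section{Non-existence for generic data}

In this section we prove Theorem~\ref{T1} and Corollary~\ref{C1}.

Let $\eta^\flat$ be the surface of the classical solution with datum $U^\flat=(0,\Phi|_{y=0})$, defined on $[0,T']$. By uniqueness it is radial. Since $\partial_t\eta^\flat(0)=|D_x|(\Phi|_{y=0})\neq0$, there exists $t_1\in(0,T')$ such that $\eta^\flat(t_1)$ is not identically zero. Being in $L^2$, this function is not affine. We define
$$
M_d=\frac2{\|\nabla_x\eta^\flat(t_1)\|_{L^\infty}},\qquad\delta_d=\mez\,\fl\big(\un_{\{y<\eta^\flat(t_1)\}};z_1,R_1\big),
$$
where the ball $\Ba(z_1,R_1)$ is chosen so that $\delta_d>0$.

Given $T>0$ and a ball $D\subset\xR^d$, let $\mathcal F_1(T,D)$ be the set of data in $X^s_q$ which have a relaxed solution on $[0,T)$ with $\partial_y\rho\le0$ in $(0,T)\times D\times\xR$. Let $\mathcal F_2(T,D)$ be the set of data which have a relaxed solution on $[0,T)$ with $\fl(\rho(t);z,r)\le\delta_d$ for all $t<T$, $r<T$ and $z\in D\times\xR$.

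\begin{prop}\label{P:nd}
If $(s,q)$ is rough, then $\mathcal F_1(T,D)$ and $\mathcal F_2(T,D)$ are closed and have empty interior in $X^s_q$.
\end{prop}

\begin{proof}
They are closed by Lemmas~\ref{L:comp} and~\ref{L:closed}. Suppose that one of them contains an open set $\mathcal U$, and take a smooth datum in $\mathcal U$. Fix $x_0\in D$ and $\zeta$ with $|\zeta|\ge M_d$. We apply Proposition~\ref{P:crest}; if $s<s_c$ we use it with $q=2$, which gives a stronger norm than that of $X^s_q$. We choose $\delta$ so small that $\delta+C_\zeta\sqrt\delta$ is much smaller than the distance from our datum to the complement of $\mathcal U$. By \eqref{cost}, the data $U_r$ of Lemma~\ref{L:seed}~i), built on $\bar U$, belong to $\mathcal U$ for small $r$.

Take for each $U_r$ a relaxed solution as in the definition of $\mathcal F_1$ or $\mathcal F_2$. By Proposition~\ref{P:zoom}, the transformed densities $\rho'$ converge to $\un_{\{y<\eta^\flat\}}$ on $[0,T')$. Any bounded set in the variables $(t',z')$ corresponds, for small $r$, to a subset of $[0,T)\times D\times\xR$.

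In the case of $\mathcal F_1$, we thus have $Q^{-1}e\cdot\nabla\rho'\le0$ on any bounded set, for small $r$. Since $Q^{-1}e\cdot e=e\cdot\nu=\langle\zeta\rangle^{-1}$, we can write $Q^{-1}e=\langle\zeta\rangle^{-1}(|\zeta|\omega,1)$ with $\omega$ a unit vector of $\xR^d$. In the limit we find
$$
|\zeta|\,\omega\cdot\nabla_x\eta^\flat\le1\quad\text{on }(0,T')\times\xR^d .
$$
But $\eta^\flat$ is radial, so the supremum of the left-hand side at time $t_1$ is $2|\zeta|/M_d\ge2$. This is a contradiction.

In the case of $\mathcal F_2$, notice that flatness is invariant under translations, rotations and dilations. Hence $\fl(\rho'(t_1);z_1,R_1)\le\delta_d$ for small $r$. By Lemma~\ref{L:closed} this passes to the limit, and contradicts the definition of $\delta_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Remove from $X^s_q$ the sets $\mathcal F_1(T,D)$ and $\mathcal F_2(T,D)$, for all rational $T$ and all balls with rational center and radius. By the Baire theorem what remains is a dense $G_\delta$ set, and its elements satisfy i) and ii).

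Now add $\|\nabla_x\eta\|_{L^\infty}$ to the norm. We repeat the proof of Proposition~\ref{P:nd} with $\zeta=\nabla_x\eta(x_0)$, using the last assertion of Proposition~\ref{P:crest}. The argument for $\mathcal F_2$ did not use the size of $\zeta$, so this set is still closed with empty interior. The same holds for $\mathcal F_1(T,D)\cap\{\sup_D|\nabla_x\eta|\ge M_d+1/l\}$, for each $l\ge1$, since we can then choose $x_0\in D$ with $|\nabla_x\eta(x_0)|\ge M_d$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
The complement of $\mathcal F_1(T,D)$ is open and dense, so the smooth data it contains are dense. They have no classical solution on $[0,T]$, since such a solution satisfies $\partial_y\rho\le0$.
\end{proof}

\section{Data at rest}

In this section we prove Theorem~\ref{T2}. Fix $\eps_0>0$ small, and let $\mathcal C$ be the complete metric space of sequences $c\in\ell^q(\xN)$ with $c_j\ge0$ and $\|c\|_{\ell^q}\le\eps_0$. For $c\in\mathcal C$ put
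$$
\eta_c(x)=\sum_{j\ge0}c_j2^{-j}\beta(2^jx).
$$
This function is radial, compactly supported, smooth outside $0$, and of class $C^1$ since $c_j\to0$. It satisfies
\begin{equation}\label{etac}
0\le\eta_c\le\eps_0|x|,\qquad|\nabla_x\eta_c|\le C\eps_0,\qquad|\nabla_x^2\eta_c|\le C\eps_0/|x| .
\end{equation}
By Lemma~\ref{L:Besov}, the map $c\mapsto(\eta_c,0)$ is continuous from $\mathcal C$ to $X^{s_c}_q$, and the norms in Theorem~\ref{T2} are $O(\eps_0)$. The initial pressure $P_c$ is the harmonic function which vanishes on the surface $\Sigma_c$ and is such that $P_c+y$ is bounded.

\subsection{The Taylor coefficient at a trough}

We shall use the Harnack inequality in the following form: if $P\ge0$ is harmonic in $\Ba(z_1,R)$, then
\begin{equation}\label{Harn}
P(z)\ge2^{1-n}\big(1-|z-z_1|/R\big)P(z_1).
\end{equation}

\begin{lemm}\label{L:Taylor}
If $\eps_0$ is small enough, then $P_c(z)\ge2^{-n}\dist(z,\Sigma_c)$ in the fluid, for all $c\in\mathcal C$.
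\end{lemm}

\begin{proof}
Since $\eta_c\ge0$, the maximum principle gives $P_c\ge-y$, and then $P_c\ge0$. Let $z=(x,y)$ be in the fluid, $\ell=\dist(z,\Sigma_c)$ and $R=|x|/10$. If $\ell\ge R$, then $P_c(z)\ge-y\ge\ell-\eta_c(x)\ge\ell/2$.

If $\ell<R$, consider the ball $\Ba(z_1,R)$ which is tangent to $\Sigma_c$ from below at a point nearest to $z$. It contains $z$, and $|z-z_1|=R-\ell$. Over its horizontal projection we have $|\nabla_x^2\eta_c|\le1/R$ by \eqref{etac}, so it is contained in the fluid. Its center satisfies $P_c(z_1)\ge-y_1\ge R-\eta_c(x_1)\ge R/2$. We conclude by \eqref{Harn}.
\end{proof}

\begin{lemm}\label{L:trough}
Let $c$ vanish for $j\ge J$, with $\|c\|_{\ell^q}<\eps_0$. Define $c^N$ by $\eta_{c^N}=\eta_c+h_{J,N}$. Then $c^N\to c$ in $\mathcal C$, and the Taylor coefficient $\ta_N$ of $(\eta_{c^N},0)$ at the origin tends to infinity.
\end{lemm}

\begin{proof}
The first point is clear since $\eps_NN^{1/q}\to0$. Denote by $\Omega$ and $P$ the domain and the pressure associated with $c^N$. Put $z_*=-r_1e$, $\varrho=|z-z_*|$, $\xi=-(y+r_1)$ and $\vartheta=\eps_N/4$.

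We claim that $\Omega$ contains $\{\xi+2\vartheta\varrho>0,\ \varrho\le r_0/2\}$. Indeed, at a point of this set, either $y<0$, or $0<y+r_1<2\vartheta(|x|+y+r_1)$. In the second case $y+r_1<\eps_N|x|$, and we apply \eqref{cone2}.

Consider the smaller cone $\mathcal O=\{\xi+\vartheta\varrho>0,\ \varrho<r_0/4\}$. By the claim, the spherical part of $\partial\mathcal O$ is at distance at least $\vartheta r_0/16$ from the surface. There, by Lemma~\ref{L:Taylor}, $P\ge2^{-n-4}\vartheta r_0$.

Let $\gamma=\vartheta/(4n)$ and $b=\varrho^{-\gamma}(\xi+\vartheta\varrho)$. Then $0\le b\le2\varrho^{1-\gamma}$ in $\mathcal O$, and $b$ vanishes on the conical part of $\partial\mathcal O$. By \eqref{lap},
$$
\Delta b\ge(\vartheta/4-\gamma n)\varrho^{-1-\gamma}=0 .
$$
Hence $P\ge c_n\vartheta r_0^\gamma\,b$ in $\mathcal O$, with $c_n>0$ depending only on $n$. In particular $P(-2r_1e)\ge c_n\vartheta r_0^\gamma r_1^{1-\gamma}$. We now apply \eqref{Harn} in the ball $\Ba(-2r_1e,2r_1)\subset\Omega$, which touches the surface at the origin. We obtain
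$$
\ta_N\ge2^{-n}c_n\vartheta\,2^{\gamma N}.
$$
This tends to infinity since $\gamma N=(\log N)^2/(16n)$.
\end{proof}

\subsection{H\"older regularity of the velocity}

The next lemma reduces the last sentence of Theorem~\ref{T2} to the preceding one, since $B^{s_c}_{2,q}\subset C^{1/2}$.

\begin{lemm}\label{L:Holder}
Let $\eta\in B^{s_c+1/2}_{2,q}$ with $q<\infty$. Let $u$ be bounded and continuous in $\{y\le\eta\}$, harmonic inside, with trace $W\in C^{1/2}(\xR^d)$. Then $\|u\|_{C^{1/2}(\Omega)}\le C\|W\|_{C^{1/2}}$, where $C$ depends only on $d$, $q$ and a bound for the norm of $\eta$.
\end{lemm}

\begin{proof}
Assume that $\|W\|_{C^{1/2}}\le1$, and fix $z_0=(x_0,\eta(x_0))$. For $j\geq 0$, let $A_j$ be the tangent affine function at $x_0$ of $\sum_{l\le j}\Delta_l\eta$. Then
\begin{equation}\label{omega}
\omega_j:=2^j\sup_{|x-x_0|\le2^{-j}}|\eta-A_j|\le C\sum_l2^{-|j-l|}\,2^l\|\Delta_l\eta\|_{L^\infty}.
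\end{equation}
By the Bernstein inequality, $\|\omega\|_{\ell^q}\le C\|\eta\|_{B^{s_c+1/2}_{2,q}}$.

Let $\Lambda_j$ be the supremum of $|u-u(z_0)|$ on $\Omega\cap\Ba(z_0,2^{-j})$, and let $L$ be a large integer. Suppose that $\omega_j\le2^{-L}$. Extended by zero, the function $(|u-u(z_0)|-2^{-j/2})_+$ is subharmonic in $\Ba(z_0,2^{-j})$. It vanishes outside a half-space whose boundary passes within $2^{1-L-j}$ of $z_0$. Comparing it with a harmonic function in a half-ball, we get
$$
\Lambda_{j+L}\le C2^{-L}\Lambda_j+2^{-j/2}.
$$
Fix $L$ such that $C2^{-L}\le2^{-1-L/2}$, and put $\lambda_j=2^{j/2}\Lambda_j$. Then $\lambda_{j+L}\le\lambda_j/2+2^{L/2}$ when $\omega_j\le2^{-L}$. For the other indices, whose number is at most $2^{Lq}\|\omega\|_{\ell^q}^q$, we use $\lambda_{j+L}\le2^{L/2}\lambda_j$. As $\Lambda_0\le2$, the sequence $\lambda_j$ is bounded, uniformly in $z_0$.

This gives the H\"older estimate when one of the two points lies on the boundary. The general case follows from the interior gradient estimate for harmonic functions.
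\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

For an integer $K\ge1$, let $\mathcal C_K$ be the set of $c\in\mathcal C$ such that $(\eta_c,0)$ has a relaxed solution on $[0,1/K)$ satisfying \eqref{HK}. This set is closed, by Lemmas~\ref{L:comp} and~\ref{L:closed}. We shall show that it has empty interior. By the Baire theorem, some $c$ then belongs to none of the sets $\mathcal C_K$. In view of Lemmas~\ref{L:Taylor} and~\ref{L:Holder}, $\eta_0=\eta_c$ has all the required properties.

Suppose that $\mathcal C_K$ has nonempty interior. Then there exist a finitely supported $c$ and $\alpha>0$, with $\|c\|_{\ell^q}+2\alpha<\eps_0$, such that $\mathcal C_K$ contains all the elements of $\mathcal C$ within distance $2\alpha$ of $c$.

Consider the classical solution with datum $U^\flat=(\alpha\beta,0)$, defined on $[0,T']$. There exists $\delta>0$ such that it does not satisfy $(H_\delta)$. Otherwise its velocity would be constant in space, hence zero since it belongs to $L^2$. Then $\psi$ would vanish for all times, and the Bernoulli equation would give $\alpha\beta=0$.

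By Lemma~\ref{L:trough}, we can fix $N$ such that $\|c^N-c\|_{\ell^q}\le\alpha$ and $K\ta_N^{-1/2}\le\delta$. Put $\bar U=(\eta_{c^N},0)$. For $r=2^{-l}$ with $l$ large, the datum
$$
U_r=\big(\eta_{c^N}+\alpha r\beta(\cdot/r),0\big)
$$
corresponds to an element of $\mathcal C_K$. So it has a relaxed solution satisfying \eqref{HK}. Under the transformation \eqref{zoom}, the terms containing $\dot Z$ cancel in the left-hand side of \eqref{HK}, and the constant $K$ is replaced by
$$
\frac\tau r\,r^{1/2}K=K\ta_N^{-1/2}\le\delta .
$$
By Lemma~\ref{L:seed}~ii), Proposition~\ref{P:zoom} and Lemma~\ref{L:closed}, the classical solution with datum $U^\flat$ satisfies $(H_\delta)$. This contradiction completes the proof.

\section{Generic data above the threshold}

In this section we prove Theorem~\ref{T3}. Since $(s,q)$ is not rough, the norm of $X^s_q$ controls that of $X^{s_c}_1$. From $\nabla_x\psi=V+B\nabla_x\eta$ and Bony's decomposition, with remainder $R$, we get
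$$
\nabla_x(\psi-T_B\eta)=V+T_{\nabla_x\eta}B+R(B,\nabla_x\eta)-T_{\nabla_xB}\eta .
$$
Recall that $B^{s_c+1/2}_{2,1}\subset W^{1,\infty}$ and $B^{s_c}_{2,1}\subset C^{1/2}$. By the usual paraproduct estimates \cite[Chapter 2]{BCD}, the left-hand side of \eqref{small} is then bounded by $C(\|U\|_{X^s_q}+\|U\|_{X^s_q}^2)$. So there is an open ball $\mathcal U$ centered at $0$ in which every smooth datum has a global classical solution, by Theorem~\ref{T:IPT}. By Proposition~\ref{P:rel}, this is its only relaxed solution on any interval $[0,T)$. By density and Lemma~\ref{L:comp}, every $U\in\mathcal U$ has at least one relaxed solution on $[0,T)$, with $\partial_y\rho\le0$.

Fix a rational $T>0$, an integer $l\ge1$, and a test function $\theta$ taken from a countable dense subset of $C^\infty_0((0,T)\times\xR^n)$. Consider the three sets of data $U\in\mathcal U$ for which, respectively,
\begin{enumerate}[i)]
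\item there are two relaxed solutions on $[0,T)$ whose integrals against $\theta$ differ by at least $1/l$;
\item there is a relaxed solution on $[0,T)$ with $\displaystyle\int_0^T\!\!\int_{\Ba(0,l)}\rho(1-\rho)\ge1/l$;
\item there is a relaxed solution on $[0,T)$ with $\displaystyle\int_0^T\!\!\int\Big(\mez|m|^2+|y||\rho-\rho_*|\Big)\le TE(U)-1/l$.
\end{enumerate}
These sets are closed in $\mathcal U$, by Lemma~\ref{L:comp} and weak semicontinuity. They contain no smooth datum, so they have empty interior. The complement of their countable union is therefore a dense $G_\delta$ subset of $\mathcal U$.

Let $U$ belong to this complement. By i), its relaxed solution is unique on every interval $[0,T)$. By ii), $\rho\in\{0,1\}$. Since $\partial_y\rho\le0$ and the potential energy is finite, we have $\rho=\un_{\{y<\eta\}}$ with $\eta\in L^\infty(0,T;L^2)$. By iii) and the energy inequality, for almost every $t$ we have $\tr S=|m|^2$ and the energy equals $E(U)$. Hence $S=m\otimes m$, and the solution is a weak solution.

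Finally, let $U_k$ be smooth data converging to $U$. By uniqueness and Lemma~\ref{L:comp}, the classical solutions $(\rho_k,m_k)$ converge weakly to $(\rho,m)$. The convergence of $\rho_k$ is strong in $L^2_{loc}$, since $\rho_k$ and $\rho$ are indicator functions. The total energies converge, and their kinetic and potential parts are both lower semicontinuous. So the norms of $m_k$ in $L^2((0,T)\times\xR^n)$ converge to the norm of $m$, and $m_k$ converges strongly. This completes the proof.

\end{document}
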